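# Proof of the quasiparticle formula for entanglement dynamics in XXZ spin-1/2 chains prepared in general solutions of the reflection equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** The entanglement entropy of an interval is determined, in the ballistic limit, for the XXZ spin-1/2 chain with $\Delta\ge1$ evolving from an arbitrary product of identical two-site states. These states correspond to the general scalar solutions of the 6-vertex reflection equation. They include the Néel, dimer, tilted Néel and tilted ferromagnetic states. We prove the formula conjectured by Alba and Calabrese, with all bound states and the whole crossover from linear growth to saturation. The proof deforms the inhomogeneities of a fused chain up to the points where the quantum determinant splits off. It uses neither Bethe vectors, nor the string hypothesis, nor a replica continuation.

## 1 Introduction

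The general solutions of the reflection equation [1] enter the theory of integrable chains in two ways. At the ends of a chain they describe arbitrary boundary fields. Faldella and Niccoli [2] solved the resulting 8-vertex spectral problem by separation of variables, as a step toward the dynamics of these models. With space and time exchanged, the same solutions describe initial states [3], and in the 6-vertex case they give all products of identical two-site states [4]. Here we solve a dynamical problem for this second family. Consider the infinite chain

$$H=\sum_x\big(S^x_xS^x_{x+1}+S^y_xS^y_{x+1}+\Delta(S^z_xS^z_{x+1}-\tfrac14)\big),\qquad \Delta\ge1,\tag{1.1}$$

prepared in $\bigotimes_x\psi_{2x-1,2x}$, where $\psi\in\mathbb C^2\otimes\mathbb C^2$ is any unit vector. Let $S_\ell(t)$ be the von Neumann entropy of $\ell$ consecutive sites at time $t\ge0$. We prove in Theorem 6.2 that

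$$S_\ell(t)=\sum_{n\ge1}\int \min\big(2|\mathsf v_n(\lambda)|\,t,\ \ell\big)\,s^{YY}_n(\lambda)\,d\lambda+o(\ell+t).\tag{1.2}$$

Here $\mathsf v_n$ and $s_n^{YY}$ are the dressed velocity and the Yang–Yang entropy density of the $n$-strings in the post-quench macrostate. They are defined explicitly in Section 2.3.

The history of (1.2) is as follows. The picture of entangled pairs of quasiparticles is due to Calabrese and Cardy [5], and it was confirmed for the free XY chain in [6]. Alba and Calabrese [7] conjectured (1.2) for interacting integrable models and tested it numerically on the chain (1.1). Exact confirmation in an interacting model was obtained for the Rule 54 automaton [8]. For generic integrable models, the initial slope has been derived from a space-time duality [9, 10]. It has also been derived for half-lines in field theory, by resumming form factors [11]. These derivations rely on the thermodynamic Bethe ansatz and on continuation in the replica index, and they do not give the crossover. In fact [9] argues that Rényi entropies admit no such quasiparticle description. To our knowledge (1.2) has not been proved before for the chain (1.1).

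Our method regards the evolved state as a tensor $K$-matrix whose inhomogeneities may be moved. The derivative of the entropy in any one of them is given by a single bounded holomorphic function. The inhomogeneities can therefore be spread according to harmonic measure at no leading cost. At the boundary of the strip of unitarity, two conjugate spins split into the quantum determinant and two other spins. This is the degeneration that underlies the separated variables of [2]. Here it releases one fermionic mode, with an explicit entropy. The main difficulty is the last distance $1/t$ from the boundary, which is treated in Section 4.

Several tools are borrowed: fusion [12–15], scalar products defined by $R$-matrices [16], and the charges of [17, 18]. The estimate (5.2) is a variant of the bounds on entangling rates of [19].

## 2 Reflection equation and pair states

### 2.1 Fused $R$-matrices

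Put $\Delta=\cosh\eta$, $\phi(u)=\sin(\eta u)/\eta$ and $J=\sinh\eta/2\eta$, with the obvious limits at $\eta=0$. The 6-vertex matrix $\check R(u)$ is the identity on $\uparrow\uparrow$ and $\downarrow\downarrow$. On $\uparrow\downarrow,\downarrow\uparrow$ it equals

$$\frac1{\phi(u+i)}\begin{pmatrix}\phi(i)&\phi(u)\\ \phi(u)&\phi(i)\end{pmatrix}.$$

Thus $\check R(u)=1-iu\,\mathsf h/J+O(u^2)$, where $\mathsf h$ is the two-site term of (1.1).

Let $V_n=\mathbb C^{n+1}$. Fusion gives maps $\check R_{nn'}(u):V_n\otimes V_{n'}\to V_{n'}\otimes V_n$, normalized to fix the product of highest vectors. We write $R=P\check R$, with $P$ the flip. We use the following standard facts [12, 13].

**(R1)** The Yang–Baxter equation holds, together with
$$\check R_{nn}(0)=1,\quad \check R_{nn'}(u)^{-1}=\check R_{n'n}(-u),\quad \check R_{nn'}(u)^*=\check R_{n'n}(-\bar u),\quad P\check R_{nn'}P=\check R_{n'n}.$$
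The entries are rational (trigonometric if $\eta>0$) and bounded at infinity. Their common denominator is $\prod_k\phi(u+ik)$, with $k=\frac{|n-n'|}2+1,\dots,\frac{n+n'}2$.

**(R2)** The determinant of $G(\delta)=\check R_{nn}(i-2i\delta)$ has a simple zero at $\delta=0$. The kernel of $G(0)$ is spanned by a non-degenerate tensor $\Omega$.

**(R3)** Write $V_n(v)$ for $V_n$ with rapidity $v$. The vector $\Omega$ spans a subrepresentation of $V_n(z+\frac i2)\otimes V_n(z-\frac i2)$. The quotient is the irreducible representation $E_n(z)=V_{n-1}(z)\otimes V_{n+1}(z)$. Crossing $V_{n'}(v)$ multiplies $\Omega$ by the quantum determinant
$$d_{nn'}(z-v)=\prod_{k=1}^{\min(n,n')}\frac{\phi\big(z-v-\frac i2(n+n'+1-2k)\big)}{\phi\big(z-v+\frac i2(n+n'+1-2k)\big)}.$$

For $\eta>0$, shifting a rapidity by $\pi/\eta$ only conjugates by $e^{i\pi S^z}$. The vectors $k_n$ below transform accordingly. We therefore take real parts in $\mathbb T=\mathbb R/\frac\pi\eta\mathbb Z$, with $\mathbb T=\mathbb R$ if $\eta=0$.

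A *line* is a space $V_n(v)$ with $v$ in the strip $|\mathrm{Im}\,v|<\frac12$, and a *chain* is an ordered list of lines. We identify all orderings of a chain, exchanging adjacent lines $v,v'$ by $\check R(v-v')$. The standard scalar product pairs a chain with the chain of conjugate rapidities, compatibly with reorderings.

A *box* is a chain invariant under conjugation, up to order, so it carries a Hermitian form. With conjugate lines placed next to each other, this form is a tensor product of matrices $\check R_{nn}(v-\bar v)$. These are positive, by continuity from $\mathrm{Im}\,v=0$. Thus a box is a Hilbert space, reorderings are unitary, and concatenation of boxes is the tensor product.

### 2.2 Pair states and the quench

Decompose $\psi=\psi_s+\psi_t+\psi_p$ along $\uparrow\downarrow-\downarrow\uparrow$, along $\uparrow\downarrow+\downarrow\uparrow$, and along the span of $\uparrow\uparrow,\downarrow\downarrow$. On the *mirror pair* $V_1(-v)\otimes V_1(v)$ define

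$$k_1(v)=\frac{\cos\eta(v+\frac i2)}{\cos(i\eta/2)}\,\psi_s+\frac{\phi(v+\frac i2)}{\phi(\frac i2)}\,\psi_t+\frac{\phi(2v+i)}{\phi(i)}\,\psi_p .$$

This is the general $K$-matrix of [20], written as a vector [4], and $k_1(0)=\psi$. Fusion [14, 15] gives vectors $k_n(v)\in V_n(-v)\otimes V_n(v)$, which we normalize to be (trigonometric) polynomials without zeros. The *pair state* $\Psi$ of a chain made of mirror pairs is the product of these vectors. We use two properties.

**(K1)** Up to a scalar, $\Psi$ depends only on the lines of the chain, counted with multiplicity.

Indeed, invariance under the exchange of two pairs is the reflection equation. The relation $\check R(-2v)k_1(v)\propto k_1(-v)$ is a direct check. Both properties are inherited under fusion.

In the ordering $(-v_1,\dots,-v_m,v_1,\dots,v_m)$, the crossing pairing turns $\Psi$ into a matrix $\mathsf K(v_1,\dots,v_m)$.

**(K2)** For $V_n(z+\frac i2)\otimes V_n(z-\frac i2)$, the matrix $\mathsf K$ has $\Omega$ as an eigenvector, with an eigenvalue that we call $\kappa_n(z)$. On the quotient it induces a multiple of the matrix $\mathsf K$ of $E_n(z)$.

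This is the statement behind the boundary $T$-system [15]. The reflection equation says that $\mathsf K$ intertwines products of $\check R$-matrices, and all the fusion maps are such products.

Put $\tau_n(v)=\langle k_n(\bar v),k_n(v)\rangle$. The pair state of the lines $v,\bar v$ and their mirrors has squared norm $|\tau_n(v)|^2$. Hence $\tau_n$ has no zero in the open strip.

A *configuration* is a triple of boxes $L,A,R$ whose concatenation is made of mirror pairs. Let $\rho_A$ be the reduced density matrix of its normalized pair state, and let $S(L,A)$ be the entropy of $\rho_A$. By (K1), adding mirror pairs to $L$ or to $R$ does not change $\rho_A$. So $L$ and $A$ may be chosen freely, and $R$ is irrelevant. Adding a box $B$ to $A$ changes $S$ by at most $\log\dim B$, since $B$ can be taken from $R$.

Spatial reflection reverses a chain and changes the signs of its rapidities. It is a symmetry of the whole construction, with $\psi$ replaced by $P\psi$.

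**Lemma 2.1.** *Let $\ell$ and $m$ be even. Let $L_m$ consist of $m$ lines $V_1(-Jt/m)$, and let $A_m$ consist of $\ell/2$ mirror pairs $V_1(\mp Jt/m)$. Then, for the sites $1,\dots,\ell$,*
$$S_\ell(t)=\lim_{m\to\infty}S(L_m,A_m).$$

*Proof.* Put $\lambda=Jt/m$, and start from a long product of vectors $k_1(\lambda)$. Apply $m$ alternating layers of gates $\check R(2\lambda)$, each exchanging adjacent lines $\lambda,-\lambda$. This is a reordering of the chain. Afterwards, the part to the left of the interval has an excess of $m$ lines $-\lambda$, and the interval is $A_m$.

Each bulk bond has received $m/2$ gates $1-2i\lambda\mathsf h/J+O(\lambda^2)$, and $k_1(\lambda)\to\psi$. The Trotter formula and the Lieb–Robinson bound [21] give convergence of the reduced density matrix. $\square$

### 2.3 Filling functions

For $z=\lambda-i\delta$ with $0<\delta<\frac12$, define the box
$$W_n(z)=V_n(z+\tfrac i2)\otimes V_n(\bar z-\tfrac i2).$$
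We call $\delta$ its *depth*. Its Gram matrix is $G(\delta)$, and its mirror is $\bar W=W_n(-\bar z)$.

Scale $\Omega$ so that $\langle\Omega,G(\delta)\Omega\rangle=2\delta+O(\delta^2)$. Choose a basis $e_j$ of $\ker\langle\Omega,G'(0)\,\cdot\,\rangle$ that is orthonormal for $G(0)$. Orthonormalizing $\Omega/\sqrt{2\delta}$ and the $e_j$ changes them by $O(\delta)$, and gives a frame $|0\rangle,|j\rangle$. By Schur's lemma we may identify the $e_j$ with an orthonormal basis of $E_n(\lambda)$.

Suppose an operator is analytic at $\delta=0$ and preserves $\mathbb C\Omega$ there. In this frame its off-diagonal blocks are $O(\sqrt\delta)$, so it converges to its block-diagonal part.

Let $\mathcal E_n\subset\mathbb T$ be the finite set where $2\lambda=0$ or $\tau_n(\pm\lambda+\frac i2)=0$. Outside this set put

$$\vartheta_n(\lambda)=\frac{|\kappa_n(\lambda)|^2}{|\tau_n(\lambda+\frac i2)|^2},\qquad b_n=-\vartheta_n\log\vartheta_n-(1-\vartheta_n)\log(1-\vartheta_n).$$

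**Lemma 2.2.** *Let $\delta\to0$.*

*(i) The matrix crossing $W_n(z)$ with a fixed box tends to the direct sum of a phase and the matrix crossing $E_n(\lambda)$. The same holds, in each factor, when two such boxes $W$ cross and both degenerate, unless their limiting $(n,\lambda)$ coincide.*

*(ii) For $\lambda\notin\mathcal E_n$, the normalized pair state of $\bar WW$ tends, up to phases, to*
$$\sqrt{\vartheta_n}\,|0\rangle\otimes|0\rangle+\sqrt{1-\vartheta_n}\,\Psi_E,$$
*where $\Psi_E$ is the normalized pair state of $E_n(-\lambda)E_n(\lambda)$. The function $\vartheta_n$ is even.*

*Proof.* The matrices in (i) are analytic by (R1) and preserve $\mathbb C\Omega$ by (R3), so the preceding remark applies.

In the ordering used to define $\mathsf K$, the mirror box has Gram matrix $G^{-1}$ and is therefore the dual of $W$. So the coefficient matrix of the pair state is the operator $\mathsf K$ on $W$. The limit in (ii) now follows from (K2). Exchanging $\bar W$ and $W$ preserves the two summands by (i), and gives the pair state at $-\lambda$ by (K1). $\square$

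Let $\mathsf s(\lambda)$ be the function $1/(2\cosh\pi\lambda)$, periodized if $\eta>0$. Its integral is $\frac12$. For families $g=(g_n)_{n\ge1}$ define

$$(\mathcal Kg)_n=\mathsf s*\big((1-\vartheta_{n-1})g_{n-1}+(1-\vartheta_{n+1})g_{n+1}\big),\qquad \mathcal D=\sum_{k\ge0}\mathcal K^k .$$

Terms with index $0$ are omitted throughout. We apply $\mathcal D$ to bounded families with finitely many nonzero components. Comparison with the simple random walk killed at $0$ shows that the series converges and is bounded uniformly in $n$. The quantities in (1.2) are

$$\rho^{\rm tot}=\mathcal D(\delta_{n1}\mathsf s),\qquad \mathsf v\rho^{\rm tot}=\mathcal D(-J\delta_{n1}\mathsf s'),\qquad s_n^{YY}=\rho_n^{\rm tot}\,b_n.\tag{2.1}$$

These are the usual Bethe–Takahashi and dressing equations for the fillings $\vartheta_n$. We show after Theorem 4.1 that $\vartheta_n$ is the filling given by string–charge duality. For example, at $\Delta=1$ one finds

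$$\frac{1-\vartheta_1}{\vartheta_1}=\frac{\lambda^2(19+12\lambda^2)}{(1+\lambda^2)(1+4\lambda^2)}\quad\text{(Néel)},\qquad \frac{1-\vartheta_1}{\vartheta_1}=\frac{3\lambda^2}{1+\lambda^2}\quad\text{(dimer)},$$

which are the known functions [18, 22].

We have $b_n+(1-\vartheta_n)\log(n(n+2))\le2\log(n+1)$. Applying this to each term of $\mathcal Dg$ and telescoping gives, for $g\ge0$,

$$\sum_n\int b_n(\mathcal Dg)_n\le2\sum_n\log(n+1)\int g_n.\tag{2.2}$$

## 3 Monodromy matrices and central properties

### 3.1 Notations

For a box $B$ with lines $V_{n_j}(v_j)$, let
$$M(v)=M^B_n(v)=R_{0m}(v-v_m)\cdots R_{01}(v-v_1)$$
be the monodromy matrix on $V_n\otimes B$. It satisfies $M(v)^*=M(\bar v)^{-1}$. For $W=W_n(z)$, the operator $M_W=M_1(z+\frac i2)M_2(\bar z-\frac i2)$ is unitary on $W\otimes B$. In this and similar products the subscripts $1,2$ label auxiliary spaces.

Put $Q=M^{-1}M'$, $\tilde Q=M'M^{-1}$ and $d(z)=\prod_jd_{nn_j}(z-v_j)$. Define

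$$X_n=\frac{\mathrm{tr}_{V_n}\tilde Q}{2\pi i(n+1)},\qquad p_n=\frac{d'}{2\pi i\,d},\qquad \sigma_n(\lambda)=\sum_{j:\,n_j=n}\mathsf s(\lambda-v_j),$$

$$\hat h_n(\lambda)=p_n(\lambda)-X_n(\lambda+\tfrac i2)-X_n(\lambda-\tfrac i2),\qquad \hat a_n=p_n-X_{n-1}-X_{n+1}.$$

Fourier transformation gives $p_n=\sigma_n+\mathsf s*(p_{n-1}+p_{n+1})$. Since $X_n$ is holomorphic and bounded on the closed strip, $X_n=\mathsf s*(p_n-\hat h_n)$. Hence

$$\hat a_n=\sigma_n+\mathsf s*(\hat h_{n-1}+\hat h_{n+1}).\tag{3.1}$$

A box $W_n(\lambda-i\delta)$ contributes to $\sigma_n$ a probability density on $\mathbb T$. Up to a bounded term, it is the Poisson kernel of width $\delta$ centred at $\lambda$. Each line contributes a bounded amount to $p_n-\sigma_n$ on $|\mathrm{Im}\,z|\le\frac14$.

By (R3), the operator $M_1(z+\frac i2)M_2(z-\frac i2)/d(z)$ fixes $\Omega$. We write its action on $e_j$ as
$$e_j\mapsto Z_j(z)\Omega+\sum_kY_{kj}(z)e_k.$$
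Here $Y$ is the monodromy matrix of $E_n(z)$ divided by $d(z)$, and it is unitary for real $z$. Define $O_j,O_j'\in\mathrm{End}\,V_n$ by $(O_j\otimes1)\Omega=(1\otimes O'_j)\Omega=e_j$. Applying both sides to $\Omega$ gives

$$\begin{aligned}M(z+\tfrac i2)\,O_j\,M(z+\tfrac i2)^{-1}&=Z_j+\sum_kY_{kj}O_k,\\ M(z-\tfrac i2)^{-1}O'_j\,M(z-\tfrac i2)&=-(ZY^{-1})_j+\sum_k(Y^{-1})_{kj}O'_k.\end{aligned}\tag{3.2}$$

Finally, let $\mathsf m(v)$ be the larger of the norms of the two maps $O\mapsto M(v)^{\pm1}OM(v)^{\mp1}$ on $\mathrm{End}\,V_n$.

### 3.2 Uniform bounds

**Lemma 3.1.** *(a) If $B$ has $m$ lines, all with $n_j\le C$, then $\|M_r(z)^{\pm1}\|\le e^{C'm|\mathrm{Im}\,z|}$ for $|\mathrm{Im}\,z|\le\frac14$, and $\|X_r\|\le C'm$ on $\mathbb T$. The constant $C'$ does not depend on $r$.*

*In (b)–(d) the constants do not depend on $B$.*

*(b) With $\delta=\frac12-|\mathrm{Im}\,v|$, we have $\mathsf m(v)\le C\delta^{-1/2}$. Moreover $\|Y(z)\|\le C$ for $-c<\mathrm{Im}\,z<0$.*

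*(c) Both $Q(v)$ and $\tilde Q(v)$ differ from $2\pi iX_n(v)$ by at most $C\mathsf m(v)$.*

*(d) For real $\mu$, we have $\|[X_r(\mu),M_W]\|\le C$, uniformly in $\mu$ and in the parameter $z$ of $W$. The same holds with $W$ replaced by a real line.*

*Proof.* (a) For one real line or one conjugate pair, $M_r$ is unitary on the real axis. It has boundedly many poles, all at distance at least $\frac12$ from that axis. Remove them by Blaschke factors and apply the maximum principle. Then multiply over the box and use Cauchy's estimate.

(b) Let $W$ consist of $V_n(v)$ and $V_n(\bar v)$. For a suitable order of these two lines, $M^{\pm1}OM^{\mp1}=M_W^{\pm1}OM_W^{\mp1}$. The Gram matrix has condition number $O(1/\delta)$, so this operator has norm $O(\delta^{-1/2})$ on $W\otimes B$.

To return to the standard norm, compress to the spectral subspace of $G(\delta)$ that tends to $\Omega^\perp$. The two norms are uniformly equivalent there. The compression of $O\otimes1$ to $\Omega^\perp$ determines $O$. Indeed, if it vanished for some $O\ne0$, then $O\otimes1$ would have rank two and its range would contain $\Omega$. This would make $O$ invertible, a contradiction.

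In the frame of Section 2.3,
$$\sqrt{2\delta}\,O_j\otimes1=|j\rangle\langle0|+O(\sqrt\delta).\tag{3.3}$$
The $(k,0)$ entry of $\sqrt{2\delta}$ times the first identity in (3.2) is therefore bounded. It equals $Y_{kj}+O(\sqrt\delta\,\|Y\|)$, which bounds $Y$.

(c) Differentiate $\check R(u-v)M_1(u)M_2(v)=M_1(v)M_2(u)\check R(u-v)$ at $u=v$. With $\mathsf r=\check R'_{nn}(0)$ this gives
$$Q_1-\tilde Q_2=M_2\,\mathsf r\,M_2^{-1}-M_1^{-1}\mathsf r\,M_1.$$
The right side is $O(\mathsf m)$. Take the trace over the second space to get the claim for $Q$, and then for $\tilde Q$.

(d) For real $\mu$, part (c) gives $X_r^{B_1B_2}=X_r^{B_1}+X_r^{B_2}+O(1)$, and (a) bounds $X_r^W$. The unitary $M_W$ identifies the boxes $WB$ and $BW$, so it conjugates $X_r^B+O(1)$ into $X_r^B+O(1)$. $\square$

From now on boxes depend on a parameter $N\to\infty$. We call a box:

- *bounded* if it has at most $CN$ lines, all with $n_j\le C$;
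- *regular* if it is bounded and $\sigma_n\le CN$ on $\mathbb T$ for all $n$;
- *flat at $\lambda_N$*, for a given $n$, if $N$ times the distance from $\lambda_N$ to the poles of $\sigma_n$ tends to infinity.

For a regular box that is flat at $\lambda_N$, we have $\sigma_n(\lambda_N+u/N)=\sigma_n(\lambda_N)+o(N)$ for bounded complex $u$.

**Lemma 3.2.** *Suppose $B$ is bounded and $\sigma_n\le CN$ on $[\lambda-\frac1N,\lambda+\frac1N]$. Then $Z(z)/\sqrt N$ and $Y(z)^{\pm1}$ are bounded for $|z-\lambda|\le c/N$. Moreover $\mathsf m(\lambda+iy)\le C'\sqrt N$ for $|y|\le\frac12$, and*
$$2\pi\hat h_n(\lambda)=\sum_jZ_j(\lambda)Z_j(\lambda)^*+O(\sqrt N).\tag{3.4}$$

*Proof.* The hypothesis keeps the poles of the Poisson kernels at distance at least $c'/N$ from $\lambda$. So $p_n=O(N)$ on a disc of radius of order $1/N$, and $d^{\pm1}$ is bounded there. By Lemma 3.1(a), so is $Y^{\pm1}$.

By (3.2) and Lemma 3.1(b), $\|Z(z)\|\le C|\mathrm{Im}\,z|^{-1/2}$ on both halves of this disc. The mean value property gives $Z=O(\sqrt N)$ on a smaller disc. The bound on $\mathsf m$ follows from (3.2) and its adjoint near the boundary of the strip, and from Lemma 3.1(b) elsewhere.

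For (3.4), expand $M_W$ with $W=W_n(\lambda-i\delta)$ as $\delta\to0$, at fixed $N$. The $\Omega$-coefficient of $M_1(z+\frac i2)M_2(z'-\frac i2)\Omega$ equals $d(z)$ when $z'=z$. By Lemma 3.1(c), its $z$-derivative at $z=z'=\lambda$ is $d(\lambda)\big(2\pi iX_n(\lambda+\frac i2)+O(\sqrt N)\big)$. Hence

$$\langle0|M_W|0\rangle=d(\lambda)\big[1-2\pi\delta\big(p_n-2X_n(\lambda+\tfrac i2)+O(\sqrt N)\big)\big]+o(\delta),$$
$$\langle0|M_W|j\rangle=\sqrt{2\delta}\,d(\lambda)Z_j(\lambda)+o(\sqrt\delta).$$

The order $\delta$ of $\langle0|M_WM_W^*|0\rangle=1$ is (3.4). $\square$

## 4 Fermionic representations

Let $\rho_n(v)$ be the partial trace of $|k_n(v)\rangle\langle k_n(\bar v)|/\tau_n(v)$ over the first factor. For a configuration $L,A,R$ and $O\in\mathrm{End}\,V_n$, define

$$\mathcal A_O(v)=\mathrm{tr}_{V_n}\big[\rho_n(v)M^L(v)^{-1}OM^L(v)\big],\qquad \gamma(v)=\sup\big|\langle\Psi|\mathcal A_O(v)\otimes\mathcal B|\Psi\rangle\big|.$$

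The supremum is over $\|O\|\le1$ and over operators $\mathcal B$ on $A$ with $\|\mathcal B\|\le1$.

**Theorem 4.1.** *Let $L$ be regular, with $A$ and $R$ arbitrary. Let $\hat a,\hat h,\sigma$ refer to $L$, and put $a=\mathcal D\sigma$.*

*1) We have $\|(\hat a_n(\lambda)-a_n(\lambda))\Psi\|=o(N)$, locally uniformly in $\lambda$. For $\lambda\notin\mathcal E_n$,*
$$\langle\Psi|\hat h_n(\lambda)|\Psi\rangle=(1-\vartheta_n(\lambda))\,a_n(\lambda)+o(N).$$

*2) Let $\lambda_N\to\lambda\notin\mathcal E_n$ and $L=L_0L_1$. Suppose that $L$ is flat at $\lambda_N$, that $L_0$ is flat at $-\lambda_N$, and that*
$$a_n(-\lambda_N)-\sigma_n^{L_1}(-\lambda_N)-a_n(\lambda_N)\ge-o(N).\tag{4.1}$$
*Then, for each $\Lambda>1$, we have $\gamma(\lambda_N-\frac i2+i\delta)=o(\sqrt N)$ uniformly for $\frac1{\Lambda N}\le\delta\le\frac\Lambda N$.*

Take for $L$ the whole initial chain of $N$ sites. Part 1 then says that the density of $p_n-X_n(\cdot+\frac i2)-X_n(\cdot-\frac i2)$ is $(1-\vartheta_n)\rho_n^{\rm tot}$. This is the string–charge formula for the hole density [18], with the charges written for an open segment. So (2.1) describes the usual post-quench macrostate.

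Informally, part 2 says that if $L$ has at least as many modes at $-\lambda$ as at $\lambda$, then its modes at $\lambda$ have their partners inside $L$. The rest of this section proves the theorem.

### 4.1 The limit algebra

Fix $n$ and $\lambda_N\to\lambda\notin\mathcal E_n$. Take limits along a free ultrafilter, in the $C^*$-algebra of bounded sequences of operators modulo those tending to zero in norm. The pair states define a state $\omega$, whose GNS vector we again denote by $\Psi$. As the ultrafilter is arbitrary, our numerical conclusions hold as ordinary limits.

For any box and $y=\mathrm{Im}\,u>0$, put
$$\zeta_j(u)=\lim N^{-1/2}Z_j(\lambda_N-u/N),\qquad Y(u)=\lim Y(\lambda_N-u/N).$$
These limits exist and are holomorphic, by (3.2) and Lemma 3.1(b). With $W=W_n(\lambda_N-u/N)$, equations (3.2) and (3.3) give

$$c_j:=M_W|j\rangle\langle0|M_W^{-1}=\sqrt{2y}\,\zeta_j(u)+\sum_kY_{kj}(u)|k\rangle\langle0|.\tag{4.2}$$

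The $c_j$ satisfy $c_jc_k=0$ and $c_j^*c_j+\sum_kc_kc_k^*=1$. Let $f_u(x)=e^{iux}\in L^2(0,\infty)$. Taking the $(0,0)$ and $(0,l)$ entries of these relations, we obtain

$$\zeta_j(u')^*\zeta_j(u)+\sum_k\zeta_k(u)\zeta_k(u')^*=\langle f_{u'},f_u\rangle\Big(1-\sum_kY_{kj}(u')^*Y_{kj}(u)\Big),\tag{4.3}$$

$$\zeta_j(u)\zeta_k(u)=0,\qquad \sum_k\zeta_k(u)Y_{lk}(u)^*=-Y_{l1}(u)^*\zeta_1(u).\tag{4.4}$$

Equation (4.3) is first obtained for $u'=u$. It extends because both sides are holomorphic in $u$ and $\bar u'$. The subtracted kernel in (4.3) is positive. Hence $f_u\mapsto\zeta_j(u)$ extends to a linear contraction $f\mapsto\zeta_j(f)$ on $L^2(0,\infty)$.

For the regular box $L$, Lemma 3.2 extends $\zeta^L$ and $Y^L$ across the real axis. On that axis, Lemma 3.1(c,d) gives $Y'Y^{-1}=-2\pi i\hat a_n+O(1)$. By (3.1) and (3.4), the derivative of $\hat a_n-\sigma_n$ is $O(N)$. Integrating, and then continuing in $u$, we find

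$$Y^L(u)=\Theta(u)Y^L(0),\qquad \Theta(u)=\Theta_0^L(u)\,e^{iu\xi},\tag{4.5}$$

where

$$\xi=2\pi\lim\frac{(\hat a_n-\sigma_n)(\lambda_N)}N,\qquad \Theta^L_0(u)=\lim\exp\Big(\frac{2\pi i}N\int_0^u\sigma^L_n(\lambda_N-u'/N)\,du'\Big).$$

The function $\Theta_0^L$ is multiplicative over sub-boxes. Each factor has modulus at most $1$ for $\mathrm{Im}\,u>0$, being a limit of Blaschke products. By Lemma 3.1(d), $\xi$ commutes with all the operators $M_W$, $\zeta$ and $Y$.

Consider a representation in which $\xi$ is a number. There $\Theta$ is an inner function, by (4.3). So $Tf_u=\Theta(u)f_u$ defines a coisometry $T$, and $\mathcal P=1-T^*T$ is the projection on $\ker T$. Equation (4.3) shows that $\|\zeta_j^L(f)\|\le\|\mathcal Pf\|$.

Now enlarge $R$ by $N$ copies of $W_n(\lambda_N-i/N)$ and their mirrors, and let $B$ be everything to the right of $L$. Any $k$ of these copies contribute to $Y^B(u)$ a factor of norm $|(u-i)/(u+i)|^k$. The remaining factor is bounded independently of $k$, by Lemma 3.1(b). Thus $Y^B(u)=0$.

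From here on, $\zeta_j$ without a superscript refers to the whole chain $LB$. Multiplying the triangular matrices of $L$ and $B$ gives
$$\zeta_j(f)=\zeta_j^L(f)+\sum_k\zeta_k^B(Tf)\,Y^L_{kj}(0).$$
Therefore

$$\zeta_j^L(f)=\zeta_j^L(\mathcal Pf)=\zeta_j(\mathcal Pf).\tag{4.6}$$

The same construction applies at $-\lambda_N$, and we mark its objects by a tilde.

### 4.2 Pair relations

Put $\mathcal N(f)=\sum_j\zeta_j(f)\zeta_j(f)^*$. In the next lemma, $W$ ranges over the boxes $W_n(\lambda_N-u/N)$ and $\bar W$ over their mirrors. The monodromies are those of the whole chain.

**Lemma 4.1.** *For every $f\in L^2(0,\infty)$:*

*(i) $\tilde{\mathcal N}(f)$ commutes with every $M_W$, and $\mathcal N(f)$ commutes with every $M_{\bar W}$;*

*(ii) $\mathcal N(f)\Psi=\tilde{\mathcal N}(\bar f)\Psi$;*

*(iii) $\omega(g\,\mathcal N(f))=(1-\vartheta_n(\lambda))\|f\|^2\omega(g)$ whenever $g$ commutes with all $M_W$ and $M_{\bar W}$.*

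*Proof.* By holomorphic polarization and density, it is enough to take $f=f_u$. Let $\Pi=1-|0\rangle\langle0|$ on $W$, and let $\tilde\Pi$ be the same projection on $\bar W$. Since $Y=0$ for the whole chain, (4.2) gives
$$M_W\Pi M_W^{-1}=2y\,\mathcal N(f_u),$$
an operator that acts trivially on $W$.

The matrix crossing $\bar W$ and $W$ conjugates $M_{\bar W}M_W$ into $M_WM_{\bar W}$. By Lemma 2.2(i), it commutes with $\Pi$ and $\tilde\Pi$ in the limit, even if the two boxes have different parameters $u$. This proves (i).

Now let $\bar W$ be the mirror of $W$, so that its parameter is $-\bar u$. Let $\Psi_W$ be their pair state. By (K1), $M_{\bar W}M_W$ fixes $\Psi_W\otimes\Psi$ up to a phase. By (i), it conjugates $\Pi$ into $2y\mathcal N(f_u)$ and $\tilde\Pi$ into $2y\tilde{\mathcal N}(\bar f_u)$. By Lemma 2.2(ii), in the limit $(\Pi-\tilde\Pi)\Psi_W=0$ and $\langle\Pi\rangle=1-\vartheta_n(\lambda)$. These two facts give (ii) and (iii). $\square$

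### 4.3 Proof of part 1

For $c$ in the spectrum of $\xi$, let $f^c=\lim_{u\to0}\mathcal Pf_u$, computed with $\xi=c$. The Fourier transform of $f^c$ is, up to conjugation and a constant, $(1-\Theta(w))/w$. So $f^c$ depends continuously on $c$, and $\|f^c\|^2=-i\Theta'(0)$.

By (4.6), $\zeta_j^L(0)=\zeta_j(f^c)$ in each irreducible representation with $\xi=c$. Hence $\zeta^L_j(0)$ is a norm limit of sums $\sum_k\chi_k(\xi)\zeta_j(f^{c_k})$, where $(\chi_k)$ is a partition of unity. Apply the polarized form of Lemma 4.1(iii) to these sums, and use (3.4) and $-i\Theta'(0)=2\pi\lim\hat a_n(\lambda_N)/N$. We get

$$\big\langle\Psi\big|\,g\,\big(\hat h_n-(1-\vartheta_n)\hat a_n\big)(\lambda)\,\big|\Psi\big\rangle=o(N),\qquad\lambda\notin\mathcal E_n,\tag{4.7}$$

for every bounded sequence $g$ that asymptotically commutes with the monodromies.

Fix $\mu\in\mathbb T$. By (3.1), the self-adjoint operator $\mathsf x=(\hat a-\sigma-\mathcal K\hat a)_n(\mu)$ also equals
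$$\sum_\pm\mathsf s*\big(\hat h_{n\pm1}-(1-\vartheta_{n\pm1})\hat a_{n\pm1}\big)(\mu).$$
By Lemma 3.1(d), we may take $g=\mathsf x/N$ in (4.7). Dominated convergence then gives $\|\mathsf x\Psi\|=o(N)$.

Put $\epsilon_n=\sup_\lambda\limsup\|(\hat a_n-a_n)(\lambda)\Psi\|/N$ and $\epsilon_0=0$. Since $a=\sigma+\mathcal Ka$, Fatou's lemma gives $\epsilon_n\le\frac12(\epsilon_{n-1}+\epsilon_{n+1})$. The sequence $\epsilon_n$ is bounded, by Lemma 3.1(a). A bounded non-negative convex sequence that starts at $0$ vanishes.

The convergence is locally uniform because $\hat a_n-a_n$ has derivative $O(N)$. The statement about $\hat h_n$ is (4.7) with $g=1$. $\square$

### 4.4 Proof of part 2

By part 1, $\Psi$ is an eigenvector of $\xi$ and of $\tilde\xi$. We restrict to their joint eigenspace, which is invariant under all the operators below. Flatness, (4.5) and (4.1) give
$$\Theta(u)=e^{iuc},\qquad|\tilde\Theta(u)|\le e^{-c\,\mathrm{Im}\,u},\qquad c=2\pi\lim a_n(\lambda_N)/N.$$
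So $L^2(0,c)$ is the range of $\mathcal P$, and it is contained in the range of $\tilde{\mathcal P}$.

Fix $u$ with $\mathrm{Im}\,u>0$, and put
$$f=\mathcal Pf_u,\qquad\Gamma_l=\sum_k\zeta_k^L(u)\,Y^L_{lk}(0)^*.$$
By (4.6), $\zeta_k^L(u)=\zeta_k(f)$. Equations (4.3) and (4.4) give $\mathcal N(f)\zeta_k(f)=\|f\|^2\zeta_k(f)$ and $\Gamma_l=-Y^L_{l1}(0)^*\zeta_1(f)$. Hence

$$\mathcal N(f)\Gamma_l=\|f\|^2\Gamma_l,\qquad\Gamma_l\,\mathcal N(f)=0.$$

By (4.6), both $\mathcal N(f)$ and $\tilde{\mathcal N}(\bar f)$ are built from operators on $L$. They therefore commute with all operators on $B$. By Lemma 4.1(i), $\tilde{\mathcal N}(\bar f)$ commutes with $M_W=M_W^BM_W^L$, hence with $M^L_W$, and hence with $\Gamma_l$, by (4.2).

Let $\mathcal B$ be any bounded sequence of operators on $A$. Using Lemma 4.1(ii) twice, we get

$$\|f\|^2\omega(\Gamma_l\mathcal B)=\omega(\mathcal N(f)\Gamma_l\mathcal B)=\omega(\tilde{\mathcal N}(\bar f)\Gamma_l\mathcal B)=\omega(\Gamma_l\mathcal B\,\tilde{\mathcal N}(\bar f))=\omega(\Gamma_l\,\mathcal N(f)\mathcal B)=0.$$

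Thus $\omega(\Gamma_l\mathcal B)=0$. This also holds if $f=0$, since then $\Gamma_l=0$.

The function $\lim N^{-1/2}(ZY^{-1})^L_l(\lambda_N-u/N)$ is holomorphic near $u=0$, by Lemma 3.2, and in the lower half-plane, by Lemma 3.1(b). Near $0$ it equals $\Gamma_l/\Theta(u)$. So its correlation with $\mathcal B$ vanishes in the whole lower half-plane.

By flatness, $Y^L(\lambda_N-u/N)^{-1}$ is bounded for bounded $u$. The matrix $\rho_n(v)$ is bounded near $\lambda-\frac i2$. The second identity in (3.2), taken at $u=-iN\delta$, now gives the claim. $\square$

## 5 Variation of the entropy

Add $V_n(-v)$ to $L$ and $V_n(v)$ at the left end of $A$. The reduced matrix on $V_n\otimes A$, continued holomorphically in $v$, is
$$\rho^{[v]}=\mathrm{tr}_{L,R}\Big[M^L(v)\big(\rho_n(v)\otimes|\Psi\rangle\langle\Psi|\big)M^L(v)^{-1}\Big].$$
Define

$$F_n(v)=\mathrm{tr}\big(\rho^{[v]}\,[Q^A(v),\log\rho_A]\big),\tag{5.1}$$

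with the logarithm taken on the support of $\rho_A$. This function is holomorphic in the strip and satisfies $F_n(\bar v)=\overline{F_n(v)}$. Let $F^*_n(v)$ denote $-F_n(-v)$ computed for the reflected configuration.

**Proposition 5.1.** *Move some lines of $A$ along a real-analytic path of configurations. If their mirror lines, lying in $L$ or in $A$, move with them, then*
$$dS=\sum_jF_{n_j}(v_j)\,dv_j,$$
*where the sum is over the moving lines of $A$. If instead $L$ stays fixed, the same formula holds with $F^*$. Moreover, with $\delta=\frac12-|\mathrm{Im}\,v|$,*
$$|F_n(v)|\le C\big(\gamma(v)\,\mathsf m^L(v)\big)^{1/2}\mathsf m^A(v)\le C'/\delta.\tag{5.2}$$
*The constants are uniform in the configuration, and locally uniform in the closed strip minus the points $\mathcal E_n\pm\frac i2$.*

*Proof.* The rank-one idempotent $|\Psi(v)\rangle\langle\Psi(\bar v)|/\prod_j\tau_{n_j}(v_j)$ is holomorphic in all rapidities, and reorderings conjugate it. Its partial trace extends $\rho_A$ holomorphically, so we may vary one rapidity at a time.

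Let the moving line $V_n(v_1)$ be the first line of $A$, with its mirror in $L$. In $\rho^{[v]}$, exchange the added line $0$ with line $1$, and trace out the first space. This transfers $V_n(v_1)$ to $L$, where it forms a mirror pair. The result is $\rho_A$ with $v_1$ replaced by $v$, namely
$$\mathrm{tr}_0\big[\check R_{01}(v-v_1)\,\rho^{[v]}\,\check R_{01}(v-v_1)^{-1}\big].$$
Since $\mathrm{tr}_0\,\rho^{[v]}=\rho_A$ for all $v$, differentiation gives $\partial_{v_1}\rho_A=\mathrm{tr}_0[\mathsf r_{01},\rho^{[v_1]}]$.

At $v=v_1$ we have $R_{01}=P_{01}$. So $Q^A(v_1)$ equals $\mathsf r_{01}$ plus an operator acting on $A$ alone. The latter contributes only a commutator with $\rho_A$, which does not affect $dS=-\mathrm{tr}(d\rho_A\log\rho_A)$. This gives (5.1). The formula for $dS$ is valid except at isolated points of the path, because the eigenvalues of $\rho_A$ are analytic along it.

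If the mirror line is in $A$, add to $L$ a mirror pair with the same rapidities, and apply the result to both lines. If $L$ is fixed, the mirror line is in $R$, and we use reflection.

For the bound, expand $Q^A-2\pi iX^A_n$ in matrix units. By Lemma 3.1(c), $F_n$ is a finite sum of terms $\langle\Psi|\mathcal A\otimes[\mathcal B,\log\rho_A]|\Psi\rangle$, with $\mathcal A=\mathcal A_O(v)$ and $\|\mathcal B\|\le C\mathsf m^A$. The term $X_n^A$ contributes zero. By the Schmidt decomposition,
$$g(z)=\langle\Psi|\mathcal A\otimes\rho_A^z\mathcal B\rho_A^{-z}|\Psi\rangle=\mathrm{tr}\big(\rho_A^{1/2-z}\mathcal A^T\rho_A^{1/2+z}\mathcal B\big).$$
This function is bounded by $\|\mathcal A\|\|\mathcal B\|$ for $|\mathrm{Re}\,z|\le\frac12$, and by $\gamma\|\mathcal B\|$ for $\mathrm{Re}\,z=0$. The three-lines theorem and Cauchy's estimate give $|g'(0)|\le4(\gamma\|\mathcal A\|)^{1/2}\|\mathcal B\|$. Finally, $\gamma$ and $\|\mathcal A\|$ are at most $C\mathsf m^L$, and Lemma 3.1(b) applies. $\square$

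Call a sequence of boxes *admissible* if it is bounded, its rapidities stay in a compact subset of the open strip, and the counting measures of its lines $V_n$, divided by $N$, converge weakly. The limits $\nu=(\nu_n)$ form its *measure*.

**Lemma 5.1.** *Fix a sequence $L$ and an ultrafilter. For admissible $A$, the limit of $S(L,A)/N$ depends only on the measure $\nu$ of $A$.*

*Suppose $\nu$ is supported on $\mathbb T$, and let $0\le\chi_n\le1$ be compactly supported cutoffs. Replace $A$ by boxes $W_n(\lambda-i\delta_0)$, with $\lambda$ distributed with density $N\chi_n\,(\mathsf s*\nu_n)$. This changes the limit by at most*
$$2\sum_n\log(n+1)\int(1-\chi_n)\,\mathsf s*\nu_n+o(1)\qquad(\delta_0\to0).$$

*Proof.* Moving every line to a grid of mesh $\epsilon$ costs $O(\epsilon N)$, by (5.2). Adding or removing a real line or a conjugate pair costs $O(1)$. So the limit is a function of $\nu$, and it is weakly continuous on measures with a common compact support. We may therefore assume that $\nu$ is atomic.

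Consider an atom at $\lambda$ made of $m$ lines. Let $\varphi$ map the unit disc conformally onto a long rectangle of half-height $\frac12-\delta_0$ centred at $\lambda$, with $\varphi(0)=\lambda$ and $\varphi'(0)>0$. Move the lines to the points $\varphi(rw_j)$, where $w_j$ are the $m$-th roots of unity. Then
$$\frac{dS}{dr}=\sum_jw_j\,\varphi'(rw_j)\,F_n^*(\varphi(rw_j)).$$
This is $m$ times a Riemann sum for a contour integral that vanishes. By (5.2), it is $O(1)$ for $r\le r_0<1$.

Let $N\to\infty$ and then $r_0\to1$. The atom is replaced by harmonic measure at no cost. As the rectangle lengthens and $\delta_0\to0$, the density on each horizontal side tends to $\mathsf s(\cdot-\lambda)$ in $L^1$. The remaining discrepancy is removed at the cost of the logarithm of its dimension. $\square$

We say that points $\lambda_j\in\operatorname{supp}\varrho$ *sample* a density $\varrho$ with discrepancy $q$ if their number in every interval is $N\int\varrho+O(q)$.

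**Lemma 5.2.** *Let $\varrho\ge0$ be Lipschitz, with support in a compact set disjoint from $\mathcal E_n$, and let the $\lambda_j$ sample it with discrepancy $q$. Consider configurations depending on $\delta\in(0,\delta_0]$, with $L$ bounded. Assume that $\sigma_n^L\le CN$ within $1/N$ of each $\lambda_j$ when $\delta\le\Lambda/N$. Put $v_j=\lambda_j-\frac i2+i\delta$. Then*

$$\frac1N\int_0^{\delta_0}\Big|\sum_jF_n(v_j)\Big|\,d\delta\le C'\Big(\delta_0\log\frac1{\delta_0}+\frac q\Lambda+\Lambda^{-1/2}+\Lambda^{3/2}\big(\gamma^*/\sqrt N\big)^{1/2}\Big)$$

*for large $N$, where $\gamma^*$ is the supremum of $\gamma(v_j)$ over $j$ and $\frac1{\Lambda N}\le\delta\le\frac\Lambda N$. The constant $C'$ is independent of $\delta_0,q,\Lambda$, and depends on $\varrho$ only through the compact set and its Lipschitz norm.*

*Proof.* For $\delta\ge\Lambda/N$, we have $|F_n|\le C/\delta$ and $|F_n'|\le C/\delta^2$. So the sum differs from $N\int\varrho F_n$ by $O(q/\delta^2)$. A primitive of $F_n$ is $O(\log\frac1\delta)$, so integration by parts gives $\int\varrho F_n=O(\log\frac1\delta)$. This range yields the first two terms.

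For $\delta\le\Lambda/N$, we have $\mathsf m^L\le C\sqrt N$ by Lemma 3.2, and $\mathsf m^A\le C\delta^{-1/2}$. Hence $|F_n(v_j)|\le C\sqrt{N/\delta}$, which yields the third term on the range $\delta\le1/\Lambda N$. On the remaining range, the first inequality in (5.2) yields the last term. $\square$

## 6 Characterization of the entanglement entropy

### 6.1 Inhomogeneous chains

For a measure $\mu$, put
$$a^\mu=\mathcal D(\mathsf s*\mu),\qquad w_n^\mu(\lambda)=a_n^\mu(-\lambda)-a_n^\mu(\lambda).$$

**Theorem 6.1.** *Let $L$ and $A$ be admissible, with measures $\mu$ and $\nu$. Suppose that $\nu$ is even and supported on $\mathbb T$. Then*

$$\lim_{N\to\infty}\frac{S(L,A)}N=\mathcal S(\mu,\nu):=\sum_{n\ge1}\int_{\mathbb T}b_n\min\big(|w^\mu_n|,\,a_n^\nu\big)\,d\lambda.$$

*Proof.* Define $r_0(n)=\log(n+1)$ and $r_{k+1}(n)=\frac12(r_k(n-1)+r_k(n+1))$, with $r_k(0)=0$. Then $r_k(n)$ is the expectation of $\log(1+\cdot)$ for the simple random walk started at $n$ and stopped at $0$. The walk is bounded in $L^1$ and is absorbed almost surely, so $r_k(n)\to0$. It is therefore enough to prove, for every $k$ and all admissible data, that

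$$\limsup\big|S(L,A)/N-\mathcal S(\mu,\nu)\big|\le\sum_nr_k(n)\,\nu_n(\mathbb T).\tag{6.1}$$

For $k=0$, both $S/N$ and $\mathcal S$ lie asymptotically between $0$ and the right side, by the dimension bound and (2.2). Assume (6.1) for $k$, and work along an arbitrary ultrafilter.

Choose even smooth cutoffs $\chi_n$ with compact support disjoint from $\mathcal E_n$, and choose parameters $q,\Lambda,\epsilon,\delta_0$. The limits will be taken in the order

$$N\to\infty,\quad\delta_0\to0,\quad\epsilon\to0,\quad\Lambda\to\infty,\quad q\to\infty,\quad\chi\to1.$$

We call an error *negligible* if, divided by $N$, it vanishes in these limits. Write $w=w^\mu$ and $\check g(\lambda)=g(-\lambda)$, and put

$$\alpha_n=\chi_n\,(\mathsf s*\nu_n),\qquad\varrho_n=\min\big(\alpha_n,(w_n-\epsilon)_+\big),\qquad\beta=\alpha-\varrho-\check\varrho.$$

These functions are non-negative and Lipschitz, uniformly in $\epsilon$. Since $w_n$ is odd, the supports of $\varrho_n$ and $\check\varrho_n$ are disjoint.

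*Step 1: spreading the lines.* Let $U(\delta)$ consist of boxes $W_n(\lambda_j-i\delta)$, where the $\lambda_j$ sample $\varrho_n$ with discrepancy $1$. Let $\bar U(\delta)$ be its mirror. Let $U_\beta(\delta)$ be a mirror-invariant family that samples $\beta$ with discrepancy $q$, each point being repeated $q$ times.

By Lemma 5.1, replacing $A$ by $U(\delta_0)U_\beta(\delta_0)\bar U(\delta_0)$ makes a negligible error. We also add the mirror pairs $U(\delta_0)\bar U(\delta_0)$ to $L$, which costs nothing.

*Step 2: pairs that cross an endpoint.* For $\delta$ decreasing from $\delta_0$ to $0$, consider

$$L(\delta)=L\,U(\delta_0)\,\bar U(\delta),\qquad A(\delta)=U(\delta)\,U_\beta(\delta_0)\,\bar U(\delta),$$

with $R(\delta)$ the mirror of $L(\delta)$. The part $U(\delta)$ of $A$ moves with its mirror in $L$, and the part $\bar U(\delta)$ moves with its mirror in $R$. Reflection exchanges the two contributions to $dS$. So it suffices to bound the first one, and we use Lemma 5.2.

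For $\frac1{\Lambda N}\le\delta\le\frac\Lambda N$, the box $L(\delta)$ is regular. Take $L_1=\bar U(\delta)$. The flatness conditions of Theorem 4.1 hold at the points $\lambda_j$, because the two supports are disjoint. For the same reason, the bound on $\sigma_n^L$ required in Lemma 5.2 holds with a constant independent of $\Lambda$.

The functions $\sigma^{L_1}/N$ are bounded and converge weakly to $\check\varrho$. The operator $\mathcal D-1$ turns this into locally uniform convergence. The functions $\sigma^{U(\delta_0)}/N$ converge to a smoothing of $\varrho$, which tends uniformly to $\varrho$ as $\delta_0\to0$. As $\mathcal D$ commutes with reflection, the left side of (4.1), divided by $N$, tends on $\operatorname{supp}\varrho_n$ to

$$w_n-\varrho_n+o_{\delta_0}(1).$$

This is positive for small $\delta_0$, since $w_n-\varrho_n\ge\epsilon$ there. So $\gamma^*=o(\sqrt N)$, and the entropy changes negligibly along the path.

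We now evaluate the limit $\delta\to0$ at fixed $N$. Start from an ordering with the pairs shared by $L$ and $A$ on the far left, and those shared by $A$ and $R$ on the far right. Only crossings covered by Lemma 2.2(i) are needed to reach the ordering $L,A,R$.

By Lemma 2.2(ii), each degenerate pair $\bar WW$ either disappears, with probability $\vartheta_n(\lambda_j)$, or becomes $E_n(-\lambda_j)E_n(\lambda_j)$. These choices are independent. Each is recorded orthogonally both in $A$ and in its complement. Therefore

$$\lim_{\delta\to0}S(L(\delta),A(\delta))=2\sum_{n,j}b_n(\lambda_j)+\mathbb E\,S(L',A'),\tag{6.2}$$

where $L'$ and $A'$ are the resulting random boxes. The first term equals $N\sum_n\int b_n(\varrho_n+\check\varrho_n)+o(N)$.

Since $S=O(N)$, the law of large numbers lets us consider only realizations whose counting measures have their expected limits. The box $L'$ is then admissible, with a deterministic measure $\mu'$. The new lines $E_n$ contribute $\mathcal K\check\varrho$ to $\mathsf s*\mu'$. Since $\mathcal D\mathcal K=\mathcal D-1$, we have for each $n$, uniformly in $\lambda$,

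$$w_n^{\mu'}=w_n-\varrho_n+\check\varrho_n+o_{\delta_0}(1).\tag{6.3}$$

*Step 3: pairs inside the interval.* Lower the depth of $U_\beta\subset A'$ from $\delta_0$ to $0$. The box $L'$ does not move. It is flat everywhere, and it is regular with a constant independent of $\epsilon$ and $\delta_0$. By (6.3), $|w^{\mu'}_n|\le\epsilon+o_{\delta_0}(1)$ on $\operatorname{supp}\beta_n$.

It follows that $\limsup_N\gamma^*/\sqrt N$ tends to $0$ as $\delta_0\to0$ and then $\epsilon\to0$, at fixed $\Lambda$. Otherwise a diagonal sequence would contradict part 2 of Theorem 4.1, with $L_1$ empty. By Lemma 5.2, the entropy again changes negligibly.

At depth $0$, each mirror pair of $U_\beta$ independently disappears or becomes a pair of boxes $E_n$. This time the choice is recorded only in $A$. So the state of the complement is the mixture of the states belonging to the resulting boxes $A''$.

By (K1), these states depend only on the number of surviving pairs in each group of $q$ identical pairs. There are $O(N/q)$ groups. The standard bounds on the entropy of a mixture give

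$$0\le\lim_{\delta\to0}S-\mathbb E\,S(L',A'')\le CN\,\frac{\log(q+1)}q,$$

which is negligible.

*Step 4: induction.* Typical boxes $A''$ are admissible, with the even real measure
$$\nu'_n=\sum_\pm(1-\vartheta_{n\pm1})\,\alpha_{n\pm1}\,d\lambda.$$
Thus $a^{\nu'}=\mathcal D\alpha-\alpha$. Since $\int\alpha_n\le\frac12\nu_n(\mathbb T)$, we also have
$$\sum_nr_k(n)\nu_n'(\mathbb T)\le\sum_nr_{k+1}(n)\nu_n(\mathbb T).$$
Apply (6.1) to $(L',A'')$. Up to negligible terms, the original $S(L,A)/N$ lies within $\sum_nr_{k+1}(n)\nu_n(\mathbb T)$ of

$$\sum_n\int b_n(\varrho_n+\check\varrho_n)+\mathcal S(\mu',\nu').\tag{6.4}$$

As $\delta_0\to0$ and $\epsilon\to0$, the function $\varrho+\check\varrho$ tends to $\varrho^0=\min(\alpha,|w|)$. By (6.3), $|w^{\mu'}|$ tends to $|w|-\varrho^0$. We have the pointwise identity

$$\varrho^0+\min\big(|w|-\varrho^0,\ \mathcal D\alpha-\alpha\big)=\min\big(|w|,\mathcal D\alpha\big).$$

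By (2.2) and dominated convergence, (6.4) therefore tends to $\sum_n\int b_n\min(|w_n|,(\mathcal D\alpha)_n)$. As $\chi\to1$, this tends to $\mathcal S(\mu,\nu)$. This proves (6.1) for $k+1$. $\square$

### 6.2 The XXZ quench

**Theorem 6.2.** *For every $\Delta\ge1$ and every unit vector $\psi\in\mathbb C^2\otimes\mathbb C^2$, formula (1.2) holds as $\ell+t\to\infty$, with $\mathsf v_n$ and $s^{YY}_n$ given by (2.1).*

*Proof.* Changing the interval by two sites changes the entropy by $O(1)$, so we may use Lemma 2.1. By (5.2), we may also replace $A_m$ by the box $A$ made of $\ell$ lines $V_1(0)$. We claim that for even $m'>m\ge4Jt$,

$$|S(L_{m'},A)-S(L_m,A)|\le C(1+t^2/m).\tag{6.5}$$

Deform $L_{m'}$ linearly, keeping $m$ lines at $-\lambda_1$ and $m'-m$ lines at $-\lambda_2$, with $m\lambda_1+(m'-m)\lambda_2=Jt$. The path starts at $\lambda_1=\lambda_2$ and ends at $\lambda_2=0$. At the end, the lines at $0$ form mirror pairs and can be dropped, leaving $L_m$.

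Along the path, add the two lines $V_1(\lambda_1)$ and $V_1(\lambda_2)$ to $A$. This changes the entropy by $O(1)$. By Proposition 5.1, the derivative with respect to $\lambda_i$ due to one line of $L$ is then $\Phi(\lambda_i)$, where $\Phi=F_1-F_1^*$. Hence
$$dS=m\big(\Phi(\lambda_1)-\Phi(\lambda_2)\big)d\lambda_1+O(|d\lambda_1|+|d\lambda_2|).$$
By (5.2), $\Phi'$ is uniformly bounded on $[0,\frac14]$. Also $|\lambda_1-\lambda_2|\le Jt/m$, and $m\lambda_1$ varies by at most $Jt$. This proves (6.5).

Put $N=\ell+t$, and pass to a subsequence on which $t/N\to\bar t$. Fix $0<\lambda_0<\frac14$, and let $m$ be the least positive even integer not smaller than $Jt/\lambda_0$. Letting $m'\to\infty$ in (6.5) gives
$$S_\ell(t)=S(L_m,A)+O(1+\lambda_0t).$$

The boxes $L_m$ and $A$ are admissible. Their measures have only an $n=1$ component: $\mu_1$ is a mass $J\bar t/\lambda_0$ at $-\lambda_0$, and $\nu_1$ is a mass $1-\bar t$ at $0$. Theorem 6.1 applies, with $a^\nu=(1-\bar t)\rho^{\rm tot}$ and

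$$w^\mu=\frac{J\bar t}{\lambda_0}\,\mathcal D\Big(\delta_{n1}\big[\mathsf s(\cdot-\lambda_0)-\mathsf s(\cdot+\lambda_0)\big]\Big).$$

As $\lambda_0\to0$, this tends to $2\bar t\,\mathsf v\rho^{\rm tot}$. By (2.2) and dominated convergence,
$$\frac{S_\ell(t)}N\to\sum_n\int\min\big(2|\mathsf v_n|\bar t,\ 1-\bar t\big)\,\rho_n^{\rm tot}b_n\,d\lambda.$$
Since the subsequence was arbitrary, (1.2) follows. $\square$

## 7 Conclusion and outlook

For the XXZ chain with $\Delta\ge1$ and all initial states given by scalar solutions of the reflection equation, the following results have been obtained.

- The entropy of an interval obeys the Alba–Calabrese formula at every fixed ratio $t/\ell$. For small ratios it grows at the rate $2\sum_n\int|\mathsf v_n|s_n^{YY}$. For large ratios its density tends to the Yang–Yang entropy of the post-quench macrostate.
- Theorem 6.1 gives the corresponding formula for inhomogeneous fused chains. By the proof of Lemma 2.1, it covers the integrable brickwork circuit with gate $\check R(2\lambda)$, for any real $\lambda$ and any two-site state.

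The proof gives no rate for the error in (1.2). It does not cover Rényi entropies or unions of several intervals. It also leaves open the regime $|\Delta|<1$ and the XYZ chain of [2]. In those cases the unitary fused representations follow the Takahashi–Suzuki pattern, and the random walk in $n$ used in Sections 4.3 and 6.1 would have to be replaced.
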